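\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=3cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Domination by symplectic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This note establishes an embedded form of symplectic domination. By a symplectic hypersurface we mean a closed symplectic submanifold of real codimension two.

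\begin{theorem}\label{main}
For each $n\geq 2$ there is an integer $d_n>0$ with the following property. Let $M$ be a closed connected oriented manifold of dimension $2n$, and let $(Z,\omega)$ be any closed connected symplectic manifold of dimension $2n+2$. Then there is a connected symplectic hypersurface $S\subset Z$ with a map $f\colon S\to M$ of degree $d_n$. In addition, one can arrange the following.
\begin{enumerate}
\item[(a)] $\pi_1(S)\cong\pi_1(M)*\pi_1(Z)$, the two projections being induced by $f$ and by the inclusion.
\item[(b)] If $[\omega/2\pi]$ is integral, $S$ is Poincar\'e dual to $k[\omega/2\pi]$, where $k$ is any sufficiently large integer.
\item[(c)] If $M$ embeds in $\R^{2n+2}$, the degree $d_n$ can be replaced by $1$.
\end{enumerate}
\end{theorem}

Fine and Panov \cite{FP} proved that every such $M$ receives a map of positive degree from some closed symplectic $2n$-manifold. They find it as a Donaldson submanifold, of codimension $n(n-1)$, in the twistor space of one of Ontaneda's negatively curved manifolds \cite{Ontaneda}. The ambient space is therefore built from $M$, and already maps to it. For simply connected $4$-manifolds there is also an explicit construction by branched covers \cite{ABCKLZ}.

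Theorem~\ref{main} says that the ambient space need have nothing to do with $M$. Cutting down by Donaldson hypersurfaces first, we see that \emph{every} closed symplectic manifold of dimension greater than $2n$ contains a symplectic submanifold dominating $M$, and this range of dimensions is the best possible. (For $n=1$ the same holds because Donaldson's curves have unbounded genus.) Codimension two is the significant case, since Gromov's h-principle for symplectic embeddings of closed manifolds begins in codimension four \cite{Gromov}.

Taking $Z=\CP^{n+1}$, we find that $M$ is dominated by a symplectic hypersurface in projective space which has the same fundamental group as $M$. In particular, every finitely presented group is the fundamental group of a symplectic hypersurface in $\CP^3$, which sharpens a theorem of Gompf \cite{Gompf}. By contrast, complex hypersurfaces in $\CP^{n+1}$ are simply connected for $n\geq2$, and so are those constructed by Donaldson. Hence in every large degree there are symplectic hypersurfaces which are not even homotopy equivalent to complex ones. The closest earlier failure of the Lefschetz hyperplane theorem that we know of is Auroux's example of disconnected symplectic hyperplane sections of the $4$-torus, described in \cite{Giroux2}.

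The proof applies Donaldson's construction twice. The first application takes place in an auxiliary symplectic manifold with overtwisted boundary, and yields a Liouville domain $W$ such that $W/\partial W$ dominates $M$. Because $W$ has boundary, it can be moved into a Darboux ball of $Z$. The second application extends $W$ to a closed hypersurface there. We need three known results, stated as Theorems~\ref{cobordism}, \ref{embedding} and~\ref{transversality}. The first supplies the auxiliary manifold.

\begin{theorem}[Eliashberg--Murphy \cite{EMu}]\label{cobordism}
Let $X$ be a compact connected cobordism of dimension at least $6$, between non-empty contact manifolds $\partial_-X$ and $\partial_+X$, with a non-degenerate $2$-form $\omega_0$ compatible with the contact structures. Suppose that $\partial_-X$ is overtwisted. Then $X$ has a Liouville form $\lambda$ which induces the given contact structures, with $\partial_-X$ concave and $\partial_+X$ convex, such that $d\lambda$ is homotopic to $\omega_0$ through non-degenerate forms.
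\end{theorem}

The second moves $W$ into a Darboux ball. From now on $\omega_0=d\lambda_0$ is the standard symplectic form on $\CC^{n+1}$, and $\lambda_0$ is its radial primitive.

\begin{theorem}[Gromov \cite{Gromov}, see {\cite[Theorem 12.1.1]{EMi}}]\label{embedding}
Let $(W,\omega)$ be a compact connected exact symplectic $2n$-manifold with non-empty boundary. Let $j\colon W\to\CC^{n+1}$ be a smooth embedding whose differential is homotopic, through injective bundle maps, to a map which pulls back $\omega_0$ to $\omega$. Then $j$ is isotopic to an embedding which pulls back $\omega_0$ to $\omega$.
\end{theorem}

We will need the form to be prescribed on the whole of $W$, so we recall why this is possible in codimension two. The h-principles for open manifolds give a symplectic embedding whose induced form is joined to $\omega$ by a path of exact symplectic forms. One can pass from one end of the path to the other by adding finitely many terms $dp\wedge dq$, where $p,q$ are functions on $W$, so that all the intermediate forms are symplectic. To add one such term, take a product neighbourhood $W\times D^2$ of the current embedding and replace $W$ by the graph of $\iota\circ(p,q)$, where $\iota$ is an area-preserving immersion of a large square in the small disc $D^2$.

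The third result is estimated transversality. A \emph{prequantum bundle} on a symplectic manifold is a Hermitian line bundle $L$ with a unitary connection of curvature $-i\omega$. Norms are taken in the metric defined by $\omega$ and a compatible almost complex structure $J$, and $C$ always denotes a constant independent of $k$.

\begin{theorem}[Donaldson \cite{Donaldson}, Auroux \cite{Auroux}, Mohsen \cite{Mohsen}]\label{transversality}
Let $P$ be a compact domain in a symplectic manifold with a prequantum bundle $L$ and a compatible $J$. Let $Y_1,\dots,Y_r\subset P$ be closed real submanifolds. There are $C,\eta>0$ and, for all large $k$, a section $\sigma$ of $L^k$ such that on $P$
\begin{equation}\label{bounds}
|\sigma|+|\dbar\sigma|\leq C,\qquad
|\nabla\sigma|+|\nabla\dbar\sigma|\leq C\sqrt k,\qquad
|\nabla^2\sigma|\leq Ck .
\end{equation}
At each point of $P$ where $|\sigma|\leq\eta$ one has $|\nabla\sigma|\geq\eta\sqrt k$. If the point lies on $Y_i$, then the restriction of $\nabla\sigma$ to $TY_i$ has a right inverse of norm at most $(\eta\sqrt k)^{-1}$.
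\end{theorem}

The assertion about real submanifolds is Mohsen's. Each transversality condition is achieved by an arbitrarily small perturbation and survives smaller ones, so the conditions can be imposed in turn. The perturbations are sums of peak sections, supported in balls whose radii tend to zero, so only a neighbourhood of $P$ plays any role.

We now adapt the construction to manifolds with concave boundary. Let $n\geq2$, and let $(P,\omega)$ be a compact connected symplectic manifold of dimension $2n+2$ with a prequantum bundle $L$. Suppose that there is a collar $[-\epsilon,\epsilon]\times Y$, with $\partial P=\{t=-\epsilon\}$, on which $\omega=d\lambda$ and $\lambda=e^t\alpha$ for a contact form $\alpha$ on $Y$. Write $\xi=\ker dt\cap\ker\alpha$. We assume given:
\begin{enumerate}
\item[(i)] a compatible $J$ on $P$ which, on the collar, preserves $\xi$ and sends $\partial_t$ to the Reeb field of $\alpha$;
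\item[(ii)] a function $h=e^{t/2}h_0$ on the collar, where $h_0\colon Y\to\CC$ vanishes transversely along a possibly empty contact submanifold $K$, such that $\dbar h=0$ wherever $h=0$;
\item[(iii)] unit sections $e_k$ of $L^k$ over the collar with $\nabla e_k=i(\beta_k-k\lambda)e_k$, where the real $1$-forms $\beta_k$ are bounded in $C^1$ independently of $k$.
\end{enumerate}

\begin{proposition}\label{concave}
For all large $k$ there is a section $s$ of $L^k$, equal near $\partial P$ to a positive function times $he_k$, which vanishes transversely and satisfies $|\dbar s|\leq Ck^{-1/4}|\partial s|$ along its zero set $S$. In particular $S$ is symplectic. The pair $(P,S)$ is $n$-connected.

If $H$ is a closed $J$-complex submanifold disjoint from the collar, we can also arrange that $s|_H$ vanishes transversely and satisfies the same inequality.
\end{proposition}

The method is to add to $\sigma$ an explicit section which is very large near $\partial P$. Auroux, Gayet and Mohsen \cite{AGM} use a related device to avoid an isotropic submanifold. Our additional term does not satisfy \eqref{bounds}, and we compensate for this with transversality along the contact planes, as in \cite{IMP,Mohsen}. When $K$ is empty, one can picture $S$ as the zero set of $\sigma$, cut off at $Y$ and closed up by a page of a Giroux--Mohsen open book \cite{Giroux1}.

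\begin{proof}
Extend $P$ slightly along the collar, and regard $Y$ and $K$ as lying in $\{t=0\}$. Take $\sigma$ from Theorem~\ref{transversality}, applied to $Y$, $K$ and $H$. Multiply it by a fixed cut-off function which vanishes near $\partial P$ and equals $1$ outside $\{t\leq-\epsilon/2\}$. This preserves \eqref{bounds}, and we will use transversality only where the cut-off equals $1$. Put
\[
A=\exp\bigl(-k(e^t-1)\bigr),\qquad \tau=Ahe_k,\qquad s=\sigma+\chi\tau ,
\]
where $\chi(t)$ equals $1$ for $t\leq\epsilon/2$ and vanishes near $t=\epsilon$. We have
\begin{equation}\label{derivative}
\nabla\tau=A\,dh\otimes e_k-ke^t(dt+i\alpha)\,\tau+i\beta_k\tau .
\end{equation}
By (i) the form $dt+i\alpha$ is complex linear, so $\dbar\tau=(\dbar h+ih\beta_k^{0,1})Ae_k$. By (ii), $|\dbar h|\leq C|h|$. It follows that
\begin{equation}\label{errors}
|\dbar\tau|\leq C|\tau|,\qquad |\nabla\dbar\tau|\leq C\bigl(k|\tau|+A\bigr).
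\end{equation}
Since $\sigma$ is bounded and $\tau$ is exponentially small where $\chi\neq1$, we obtain
\begin{equation}\label{dbars}
|\dbar s|\leq C(1+|s|)\quad\text{on }P .
\end{equation}

We claim that, for large $k$,
\begin{equation}\label{claim}
|\nabla s|\leq k^{1/4}(1+|s|)\ \text{ at }x
\quad\Longrightarrow\quad
|s|\geq\eta/4\ \text{ and }\ |\nabla\dbar s|\leq C\sqrt k\ \text{ at }x .
\end{equation}
Fix a small $\delta>0$, to be specified below independently of $k$. Outside the region $\{t\leq\delta/\sqrt k\}$, the section $\chi\tau$ and its first two derivatives tend uniformly to zero. There \eqref{claim} follows from the properties of $\sigma$.

Suppose, then, that $x=(t,y)$ satisfies the hypothesis of \eqref{claim} and that $t\leq\delta/\sqrt k$. At $x$ we have $|\nabla\tau|\leq C\sqrt k+k^{1/4}|\tau|$. Evaluating \eqref{derivative} on $\partial_t$ gives
\[
\nabla_{\partial_t}\tau=\bigl(\tfrac12-ke^t+i\beta_k(\partial_t)\bigr)\tau ,
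\]
and therefore $|\tau|\leq C/\sqrt k$. Returning to \eqref{derivative}, we find $A|dh|\leq C\sqrt k$. As $|h|+|dh|$ is bounded below, $A\leq C\sqrt k$. With \eqref{errors}, this proves the bound on $\nabla\dbar s$. It also shows that $t\geq-C(\log k)/k$, so that $|t|\leq\delta/\sqrt k$.

Assume for a contradiction that $|s(x)|<\eta/4$. Then $|\sigma(x)|<\eta/2$. We distinguish two cases.
\begin{itemize}
\item If $y$ is within $\delta/\sqrt k$ of $K$, let $y'$ be the nearest point of $K$ and let $\zeta=\xi\cap\ker dh$. This is a smooth distribution near $K$, and along $K$ it is a hyperplane in $TK$.
\item Otherwise let $y'=y$ and $\zeta=\xi$, a hyperplane in $TY$.
\end{itemize}
The distance from $x$ to $y'$ is at most a fixed multiple of $\delta/\sqrt k$. By \eqref{bounds}, we can choose $\delta$ so that between these two points $\sigma$ changes by at most $\eta/2$, and $\nabla\sigma$ by at most $\eta\sqrt k/2$, after parallel transport. Then $|\sigma(y')|\leq\eta$. The image of the right inverse in Theorem~\ref{transversality} is a real $2$-plane in $T_{y'}K$ or $T_{y'}Y$ respectively, so it contains a unit vector $v'\in\zeta$, and $|\nabla_{v'}\sigma|\geq\eta\sqrt k$. Transporting $v'$ to $x$ and projecting to $\zeta$ gives a unit vector $v\in\zeta_x$ with $|\nabla_v\sigma|\geq\eta\sqrt k/3$.

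On the other hand $v\in\xi$, so \eqref{derivative} gives $|\nabla_v\tau|\leq A|dh(v)|+C$. In the first case $dh(v)=0$. In the second case $|h(x)|\geq\delta/(C\sqrt k)$, and so $A=|\tau|/|h|$ is bounded. Either way $\nabla_v\tau$ is bounded, whence $|\nabla s|\geq\eta\sqrt k/4$. This contradicts the hypothesis and proves \eqref{claim}.

At a zero of $s$, \eqref{dbars} and \eqref{claim} give $|\dbar s|\leq C$ and $|\nabla s|>k^{1/4}$. This proves transversality and the stated inequality. The assertion about $H$ follows from Theorem~\ref{transversality}, since $s=\sigma$ there.

It remains to check that Donaldson's proof of the Lefschetz theorem applies. On $P\setminus S$ put $F=\log|s|$ and $\theta=\nabla s/s$. Then
\[
dF=\Re\theta,\qquad dF\circ J=-\Im\theta+2\Im\theta^{0,1},\qquad d\theta=-ik\omega .
\]
At a critical point of $F$ we have $|\partial s|=|\dbar s|$, so by \eqref{dbars} the hypothesis of \eqref{claim} holds. Consequently $|\theta|\leq C$ and $|\nabla\theta^{0,1}|\leq C\sqrt k$ there. For every unit vector $v$ at that point,
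\[
\Hess F(v,v)+\Hess F(Jv,Jv)=-d(dF\circ J)(v,Jv)=-k+O(\sqrt k)<0 .
\]
A subspace on which the Hessian is non-negative thus contains no complex line, so the index is at least $n+1$. This remains true after a small perturbation making $F$ a Morse function. Near $\partial P$ we have $\partial_tF=\frac12-ke^t<0$, so $F$ has a descending gradient-like field which points into $P$ along the boundary. Up to homotopy, $P$ is therefore obtained from a tubular neighbourhood of $S$ by attaching cells of dimension at least $n+1$.
\end{proof}

The first use of Proposition~\ref{concave} is the construction of $W$.

\begin{proposition}\label{liouville}
Let $n\geq2$, let $\Omega\subset\CC^{n+1}$ be a compact connected domain with smooth connected boundary, and let $a\in H_{2n}(\Omega;\Z)$. There is a connected Liouville domain $W$ of dimension $2n$ with connected boundary, embedded as a symplectic submanifold of $(\CC^{n+1},\omega_0)$ with trivial normal bundle, together with a map $W/\partial W\to\Omega$ which is an isomorphism on $\pi_1$ and sends the fundamental class to $a$.
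\end{proposition}

\begin{proof}
Let $H\subset\CP^{n+1}$ be a hyperplane, and scale the Fubini--Study form so that $L=\mathcal O(1)$ is a prequantum bundle. The complement of $H$ is the open ball of radius $\sqrt2$ in $(\CC^{n+1},\omega_0)$. If $w$ is a holomorphic section of $L$ vanishing on $H$, then $e=w/|w|$ satisfies $\nabla e=-i\lambda_0e$.

Place a small copy of $\Omega$ inside the ball of radius $\frac12$, and join it by a thin solid tube to the shell $\{\frac12\leq|x|\leq1\}$. Call the union $X$. Let $\partial_+X$ be the unit sphere, with its standard contact structure, and let $\partial_-X$ be the other boundary component. By \cite{BEM}, the almost contact structure induced on $\partial_-X$ is homotopic to an overtwisted contact structure. Theorem~\ref{cobordism} now gives a Liouville form $\lambda$ on $X$. After multiplying $\lambda$ by a small constant and inserting a piece of the symplectisation of $\partial_+X$, we may assume that $\lambda=\lambda_0$ near the unit sphere.

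Let $P\subset\CP^{n+1}$ be the union of $X$ and the complement of the unit ball. We give it the form $\omega$ which is $d\lambda$ on $X$ and Fubini--Study elsewhere, and we extend $\lambda$ by $\lambda_0$ to $P\setminus H$. The formula $\nabla e=-i\lambda e$ makes $L$ a prequantum bundle on $P$. Since $P\simeq\Omega\vee\CP^n$, there is a collapsing map $p\colon P\to\Omega$ which is an isomorphism on $\pi_1$ and is constant near $H$.

Regard $a$ as a class in $H_{2n}(P)\cong H^2(P,\partial P)$. Its image in $H^2(P)$ vanishes, because $a$ is null-homologous in $\CP^{n+1}$. So $a$ comes from $H^1(\partial P;\Z)$, and there is a map $h_0\colon\partial P\to S^1$ such that the Chern class of $L^k$ relative to the trivialisation $h_0e^{\otimes k}$ is dual to $k[H]+a$. Apply Proposition~\ref{concave} with this $h_0$, with $e_k=e^{\otimes k}$, and with $J$ standard near $H$. As $h_0$ has no zeros, the result is a \emph{closed} connected symplectic submanifold $S_0\subset P$. The map $p\colon S_0\to\Omega$ is an isomorphism on $\pi_1$ and sends $[S_0]$ to $a$.

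The submanifolds $S_0$ and $H$ meet transversely, and their intersection $D$ is symplectic, with the intersection orientation. Each component of $D$ is dual to a positive class in $H^2(\CP^n)$. As $n\geq2$, two components would intersect, so $D$ is connected. Let $W=S_0\cap\{|w|\geq\rho\}$ for a small $\rho>0$. In a local unitary frame near a point of $D$, the form $\lambda$ is the sum of $-d\arg w$ and a smooth form. Hence, along $\partial W$, the leading term of $-d|w|\wedge\lambda\wedge\omega^{n-1}$ as $\rho\to0$ is $d|w|\wedge d\arg w\wedge\omega^{n-1}$, which is positive on $S_0$. This says that the Liouville field of $\lambda|_W$ points outwards, so $W$ is a Liouville domain.

Both $W$ and $\partial W$ are connected. The map $p$ descends to $W/\partial W\simeq S_0/D$ and sends the fundamental class to $a$. It is still an isomorphism on $\pi_1$, since $\pi_1(D)$ maps trivially to $\pi_1(S_0)=\pi_1(\Omega)$.

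Finally, $W$ is smoothly embedded in $P\setminus H\subset\CC^{n+1}$, with normal bundle $L^k|_W$, which is trivial. On $P\setminus H$ the forms $d\lambda$ and $\omega_0$ are homotopic through non-degenerate forms. There is therefore a path of automorphisms of the tangent bundle from the identity to one which pulls back $\omega_0$ to $d\lambda$. Restricting this path to $TW$ verifies the hypothesis of Theorem~\ref{embedding}, which gives the required embedding.
\end{proof}

The last ingredient is purely topological.

\begin{lemma}\label{domain}
For each $n\geq2$ there is an integer $d_n>0$ as follows. For every closed connected oriented $2n$-manifold $M$ there are $\Omega$ and $a$ as in Proposition~\ref{liouville}, and a map $\Omega\to M$ which is an isomorphism on $\pi_1$ and sends $a$ to $d_n[M]$.
\end{lemma}

\begin{proof}
We first find a map from $S^{2n+1}$ to the suspension $\Sigma M$ whose degree is positive and depends only on $n$. Let $G$ be Milnor's free simplicial group on a pointed simplicial set representing $M$, and let $G=\Gamma_1\supset\Gamma_2\supset\cdots$ be its lower central series. Then $G\to G/\Gamma_2$ induces on $\pi_{2n}$ the Hurewicz map of $\Sigma M$, so there is an exact sequence
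\[
\pi_{2n+1}(\Sigma M)\longrightarrow H_{2n}(M;\Z)\overset{\partial}{\longrightarrow}\pi_{2n-1}(\Gamma_2).
\]
Curtis \cite{Curtis} proved that, for a connected free simplicial group, the connectivity of $\Gamma_r$ is bounded below by a function of $r$ alone which tends to infinity. So $\pi_{2n-1}(\Gamma_{\ell+1})=0$ for some $\ell$ depending only on $n$.

Let $\phi$ be the endomorphism of $G$ which squares each free generator. It acts on $\Gamma_r/\Gamma_{r+1}$ as multiplication by $2^r$, so $\phi_*-2^r$ maps $\pi_{2n-1}(\Gamma_r)$ into the image of $\pi_{2n-1}(\Gamma_{r+1})$. Thus $\prod_{r=2}^\ell(\phi_*-2^r)$ annihilates $\pi_{2n-1}(\Gamma_2)$. Since $\phi_*\partial[M]=2\,\partial[M]$, the integer $d_n=\prod_{r=2}^\ell(2^r-2)$ annihilates $\partial[M]$. This gives a map $u\colon S^{2n+1}\to\Sigma M$ of degree $d_n$.

View $\Sigma M$ as the union of two cones on $M$, and make $u$ simplicial. By the Mayer--Vietoris sequence for the preimages of the cones, $u^{-1}(M)$ carries a homology class which maps to $d_n[M]$. So does its $2n$-skeleton $Q$, which we may regard as a polyhedron in $\R^{2n+1}$. Attach finitely many $1$-cells and $2$-cells to $Q$ to obtain a connected polyhedron $Q'$, over which $u|_Q$ extends to a map to $M$ inducing an isomorphism on $\pi_1$. Triangulate $Q'$ with $Q$ as a full subcomplex, and send the other vertices to generic points of $\R^{2n+1}\times(0,\infty)$. The new simplices have dimension at most $2$ and $2n+2\geq6$, so this embeds $Q'$ in $\R^{2n+2}$. Take $\Omega$ to be a smooth regular neighbourhood. Its boundary is connected because $Q'$ is connected and has codimension two.
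\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\Omega$ and $a$ from Lemma~\ref{domain}. For (c), take instead a tubular neighbourhood of $M$ and $a=[M]$. Let $(W,\lambda_W)$ be the Liouville domain given by Proposition~\ref{liouville}. After a homothety, it lies in a Darboux ball $B\subset Z$.

Suppose first that $[\omega/2\pi]$ is integral, and let $L$ be a prequantum bundle on $Z$. By the symplectic neighbourhood theorem, $B$ contains a product $W\times D^2$, where $D^2$ is a small disc with coordinate $z=x+iy$. Rounding the corners gives a Liouville domain $U\subset B$, with Liouville form
\[
\lambda=\lambda_W+\tfrac12(x\,dy-y\,dx).
\]
Both $\lambda$ and $z$ extend a little beyond $U$. The manifold $P=Z\setminus\operatorname{int}U$ has concave boundary, with a collar inside $B$ given by the Liouville flow. Since $W$ has a spine of dimension at most $2n-1$, the domain $U$ is a regular neighbourhood of a polyhedron of codimension at least three. So $P$ is connected and $\pi_1(P)=\pi_1(Z)$.

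We now provide the data (i)--(iii). Take $h=z$. The Liouville field $\partial_t$ satisfies $\partial_tz=z/2$, so $h$ has the required form, with $K=\partial W\times\{0\}$. Near $K$ the boundary of $U$ is $\partial W\times D^2$. Along $K$, therefore, the Reeb field is tangent to $K$, and $\xi$ is the symplectic direct sum of $\xi\cap TK$ and the $z$-plane. Choose a $t$-invariant $J$ on the collar as in (i), which preserves this splitting and is standard on the $z$-plane, and extend it to $P$. Then $\dbar h=0$ wherever $h=0$.

For (iii) we argue as in \cite{AGM}. Over $B$, trivialise $L^k$ so that $\nabla=d-ik\lambda_0$. The form $\gamma=\lambda-\lambda_0$ is closed on the union $U'$ of $U$ and the collar. Fix a finite-dimensional space of closed $1$-forms representing $H^1(U';\R)$. In a bounded subset of this space we can find, for each $k$, a form $\beta_k$ such that $\beta_k-k\gamma$ has periods in $2\pi\Z$. There is then a function $e_k\colon U'\to S^1$ with $de_k=i(\beta_k-k\gamma)e_k$. As a section of $L^k$, it satisfies $\nabla e_k=i(\beta_k-k\lambda)e_k$.

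For all large $k$, Proposition~\ref{concave} gives a section of $L^k$ over $P$ with connected symplectic zero set $S_1$. This section extends over $U$ as a positive function times $ze_k$. The zero set of the extended section is
\[
S=W\cup_{\partial W}S_1 ,
\]
a connected symplectic hypersurface dual to $k[\omega/2\pi]$. Collapsing $S_1$ to a point gives the map
\[
f\colon S\longrightarrow W/\partial W\longrightarrow\Omega\longrightarrow M ,
\]
which has degree $d_n$, or degree one in case (c). By Proposition~\ref{concave}, inclusion induces isomorphisms $\pi_1(S_1)\cong\pi_1(P)\cong\pi_1(Z)$. The connected manifold $\partial W$ lies in $B$, so its fundamental group maps trivially to $\pi_1(S_1)$. Van Kampen's theorem now gives
\[
\pi_1(S)\cong\pi_1(W/\partial W)*\pi_1(S_1)\cong\pi_1(M)*\pi_1(Z).
\]
The map $f$ is trivial on the second factor and, as $W\subset B$, the inclusion is trivial on the first. This completes the proof when $[\omega/2\pi]$ is integral.

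In general, choose a symplectic form $\omega'$ which equals $\omega$ on $B$, has $[\omega'/2\pi]$ rational, and is so close to $\omega$ that some $\omega'$-compatible almost complex structure is tamed by $\omega$. Run the argument above for an integral multiple of $\omega'$, changing this almost complex structure only inside $B$. The resulting $J$ is still tamed by $\omega$. As $k\to\infty$ the tangent spaces of $S_1$ become uniformly close to $J$-complex subspaces, so for large $k$ the hypersurface $S$ is symplectic for $\omega$ as well.
\end{proof}

We end with two remarks on sharpness. First, the lower bound on $k$ in (b) must in general depend on $M$. For $Z=\CP^3$, adjunction determines $\chi(S)$ from $k$, whereas $\pi_1(S)\cong\Z^r$ forces $\chi(S)\geq2-2r+\binom r2$.

Second, degree one is not always possible. If $Z$ is spin and $[S]$ is divisible by two, then $S$ is spin, and so is any manifold which it dominates with odd degree. However, the maps we construct are constant outside a ball in $Z$, and among such maps the symplectic condition imposes no restriction on the degree. Indeed, suppose that a smooth closed oriented submanifold of $Z$, of codimension two, has a map of degree $d$ to $M$ which is constant outside a ball. Intersecting it with a slightly larger ball and capping off with a Seifert surface, we obtain a closed oriented submanifold $N\subset\R^{2n+2}$ with a map of degree $d$ to $M$. Take $\Omega$ to be a neighbourhood of $N$, with its components joined by tubes, and take $a=[N]$. The proof above then gives a symplectic hypersurface with a map of the same degree. We have not determined the least degree for maps which are not localised in this way.

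\end{document}
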